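\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{Theorem}{Theorem}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Gm}{\mathbf{G}_m}

\begin{document}
\title{The Brauer map in codimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent Using extensions of twisted vector bundles and local cohomology, we prove that on every separated noetherian algebraic space, every cohomological Brauer class comes from an Azumaya algebra outside codimension $3$. This removes the generic regularity hypothesis from a theorem of Mathur. We then show that the bound is optimal for normal varieties, and that Mathur's theorem on contractions of curves fails for contractions of surfaces. Such contractions yield: (1) a normal three-dimensional algebraic space with one singular point, such that $\Br\neq\Br'$ on every open neighborhood of that point, and (2) a complete normal complex variety of dimension three with $\Br\neq\Br'$.
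\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Grothendieck asked in \cite{Brauer2} whether the group $\Br(X)$ of classes of Azumaya algebras is all of $\Br'(X)=\HH^2(X,\Gm)_{\mathrm{tors}}$. A class lying in $\Br(X)$ is called \emph{geometric}. He showed that on a regular noetherian scheme each class becomes geometric once a closed set of codimension $\geq 3$ is removed. Gabber proved that $\Br=\Br'$ for separated unions of two affine schemes \cite{Gabber} and for schemes with an ample line bundle (see \cite{deJong}). Schr\"oer did so for separated geometrically normal surfaces \cite{Schroer}, while Edidin, Hassett, Kresch and Vistoli found a non-separated normal surface where equality fails \cite{EHKV}.

The work closest to ours is that of Mathur \cite{Mathur}, who established the following for a separated noetherian algebraic space $X$:
\begin{enumerate}
\item If $X$ has an affine open subscheme with affine complement, then $\Br(X)=\Br'(X)$.
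\item If $X$ has a dense regular open subspace, then each class in $\Br'(X)$ is geometric outside codimension $3$.
\item If $X$ arises from a quasi-projective scheme over a field by contracting a one-dimensional locus to finitely many points, then $\Br(X)=\Br'(X)$.
\end{enumerate}

\noindent The hypothesis in (2) excludes every space which is not generically reduced, and its removal is left open in \cite[\S 3.2]{Mathur}. Our first result removes it, without any assumption of excellence or of finite type over a base.

\begin{Theorem}\label{main}
Let $X$ be a separated noetherian algebraic space and $\alpha\in\Br'(X)$. Then $\alpha$ is geometric on an open subspace $U$ whose complement has codimension $\geq 3$. One may require $U$ to contain any given finite subset of an affine open subscheme of $X$. In particular, $\Br(X)=\Br'(X)$ if $\dim X\leq 2$.
\end{Theorem}

The construction behind this theorem also applies to untwisted sheaves. Gross conjectured that separated schemes have the resolution property outside codimension $3$ \cite[Conjecture 2.0.3]{GrossThesis}. Mathur and Schr\"oer proved this for reduced excellent schemes, and removed reducedness over fields of positive characteristic \cite{MS}. We obtain the general noetherian case:

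\begin{corollary}\label{gross}
On a separated noetherian algebraic space, each coherent sheaf is a quotient of a vector bundle outside a closed subset of codimension $\geq 3$. A separated noetherian scheme has the resolution property outside a closed subset of codimension $\geq 3$.
\end{corollary}

Can one go beyond codimension $2$, or contract more than curves? The recent paper \cite[\S 1 and Remark 2.4]{GHM} cites (3) among the few results for non-quasi-projective varieties, and records the existence of a separated counterexample as an open problem. For three-dimensional algebraic spaces even the Zariski-local question is raised in \cite[\S 4.4]{Mathur}, where it is answered positively over $\overline{\mathbf{F}}_p$. Over $\CC$ the answer is negative:

\begin{Theorem}\label{space}
There is a smooth projective complex threefold $Y$ and a morphism $f:Y\to X$ onto a proper normal algebraic space, contracting a connected surface to a point $x$ and an isomorphism elsewhere, such that for every open neighborhood $U$ of $x$
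\begin{enumerate}
\item all vector bundles on $U$ are trivial,
\item $\Br(U)=0$, and
\item $\Br'(U)$ contains $\QQ/\ZZ$.
\end{enumerate}
\end{Theorem}

This space is not a scheme, but a suitable finite cover of it is a scheme which still lacks Azumaya algebras:

\begin{Theorem}\label{variety}
There is a complete normal complex variety $X''$ of dimension three, obtained from a normal projective variety by contracting a surface to finitely many points, such that $\Br'(X'')/\Br(X'')$ contains $(\QQ/\ZZ)^4$.
\end{Theorem}

Thus the bound in Theorem \ref{main} is optimal, even for normal varieties. Moreover, curves cannot be replaced by surfaces in (3), and two affine strata cannot be replaced by three in (1). See Remarks \ref{strata} and \ref{higher}.

For Theorem \ref{main} we use (1) to find two twisted vector bundles, each defined at the codimension $2$ points which the other misses, and we construct an extension of one by the other which is defined at all such points. This is a variant of Serre's construction. Gluing local extensions after killing an obstruction in $\HH^2$ is also the strategy of Schr\"oer--Vezzosi \cite{SV} and Gross \cite{Gross} for the resolution property of surfaces.

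The examples are modeled on Nagata's surface (see \cite[\S 4.3]{Mathur}), with cycles of codimension two taking the place of line bundles. One part of the contracted surface forces a Bogomolov inequality on all vector bundles on $X$, semistable or not. Another part, analyzed with Nori's connectivity theorem \cite{Nori}, forces equality. So all these bundles become flat on $Y$.

\section{Twisted Sheaves and Affine Strata}

In this section and the next, $X$ is a separated noetherian algebraic space.

\subsection{Twisted vector bundles}

Fix a $\mu_n$-gerbe $\mathscr{X}\to X$. A \emph{twisted sheaf} over an $X$-space $T$ is a quasi-coherent sheaf on $\mathscr{X}\times_XT$ on which the inertia acts by the standard character. If $A$ and $B$ are twisted vector bundles over $T$, then $\mathcal{H}om(B,A)$ is a vector bundle on $T$, and its $\HH^1$ classifies the extensions of $B$ by $A$. Each $\alpha\in\Br'(X)$ comes from a $\mu_n$-gerbe for some $n$, and $\alpha|_T$ is geometric if and only if there is a twisted vector bundle of constant positive rank over $T$ \cite[\S 2.2]{Mathur}.

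For a point $\eta$ of $X$ we write $\cO^h_\eta$ for its henselian local ring and $\Omega_\eta$ for the punctured spectrum of this ring. The \emph{codimension} of $\eta$ is $\dim\cO^h_\eta$.

\begin{definition}
An open subspace of $X$ is \emph{big} if it contains all points of codimension $\leq 1$. A finite set of points is \emph{admissible} if its points of codimension $\geq 3$ lie in a common affine open subscheme.
\end{definition}

The codimension $2$ points outside a big open subspace are generic points of its complement, so there are only finitely many.

\begin{lemma}\label{glue}
Let $V$ be a twisted vector bundle over a big open $W\subset X$. Suppose that for each codimension $2$ point $\eta\notin W$, the bundle $V|_{\Omega_\eta}$ extends to a twisted vector bundle over $\cO^h_\eta$. Then $V$ extends over an open subspace containing $W$ and all points of codimension $2$. A map from $V$ to a twisted coherent sheaf on $X$ extends as well, provided it does so over each $\cO^h_\eta$.
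\end{lemma}

\begin{proof}
Put $Z=X\setminus W$. The data over $\cO^h_\eta$ spread out to an elementary \'etale neighborhood $X_\eta\to X$. As $\eta$ is a generic point of $Z$, we may shrink the $X_\eta$ so that the maps $X_\eta\times_XZ\to Z$ are open immersions with disjoint images. We then glue along the resulting \'etale Mayer--Vietoris squares \cite[Theorem B]{HR}.
\end{proof}

\subsection{Spaces with two affine strata}

We say that $U$ has \emph{two affine strata} if it has an affine open subscheme whose reduced complement is affine. We need three known results.

\begin{proposition}\label{known}
Let $U\subset X$ be an open subspace with two affine strata.
\begin{enumerate}
\item Any finite set of points of codimension $\leq 1$ in $X$ lies in an affine open subscheme.
\item $\Br(U)=\Br'(U)$.
\item Each coherent sheaf on $U$ is a quotient of a vector bundle of constant rank.
\end{enumerate}
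\end{proposition}

\begin{proof}
See \cite[\S 3.1]{Mathur} for (1) and (2), and \cite[\S\S 3--5]{MS} for (3).
\end{proof}

\begin{lemma}\label{twostrata}
Let $K$ be an admissible set.
\begin{enumerate}
\item There is a dense affine open $U_0\subset X$ containing the points of $K$ of codimension $\geq 3$.
\item Let $S$ be the reduced complement of such a $U_0$, and let $K'$ be a finite set of points of codimension $\leq 2$ in $X$. There is a dense affine open $S_0\subset S$ such that the open subspace $U=U_0\cup S_0$ contains $K\cup K'$. It is big and has two affine strata.
\item $\HH^2(U,M)=0$ for every quasi-coherent sheaf $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take an affine open containing these points, and add a dense affine open of the complement of its closure. Since $S$ is nowhere dense, its points of codimension $\leq 2$ in $X$ have codimension $\leq 1$ in $S$, and those of codimension $1$ in $X$ are generic points of $S$. So (2) follows from Proposition \ref{known}(1) applied to $S$.

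The inclusion $i:U_0\to U$ is affine, so $i_*i^*M$ has no higher cohomology. Neither do the kernel and cokernel of $M\to i_*i^*M$, since they are filtered unions of sheaves on thickenings of $S_0$, which are affine. This gives (3).
\end{proof}

\section{Brauer classes are Geometric in codimension 2}

\subsection{Local extensions}

The first lemma rests on the usual general position argument of Forster and Swan.

\begin{lemma}\label{local}
Let $\eta$ be a point of codimension $2$. Let $A$ and $B$ be twisted vector bundles over $\Omega_\eta$ of rank $r>0$ and trivial determinant, one of which extends to a twisted vector bundle over $\cO^h_\eta$. Then for some $e\geq 1$ there is a twisted vector bundle $V$ over $\cO^h_\eta$ and an exact sequence
\[0\to A^{\oplus e}\to V|_{\Omega_\eta}\to B^{\oplus e}\to 0.\]
If $A$ extends and $\bar B$ is a given coherent extension of $B$, we may require the surjection to come from a map $V\to\bar B^{\oplus e}$.
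\end{lemma}

\begin{proof}
There is a twisted line bundle over some finite \'etale local extension $R$ of $\cO^h_\eta$, say of degree $e$. It suffices to find a sequence with $e=1$ over $R$ and push it forward. Tensoring with the inverse of the twisted line bundle, we may assume that $A$ and $B$ are untwisted bundles with trivial determinant on the punctured spectrum $\Omega$ of $R$. After dualizing if necessary, $A$ extends and is therefore free. Fix a finite $R$-module $\bar B$ extending $B$.

The scheme $\Omega$ is noetherian, Jacobson and one-dimensional. Given finitely many closed points of $\Omega$ and a proper subspace of the fiber of $B$ at each, some element of $\bar B$ avoids all these subspaces, because the corresponding primes are incomparable. Suppose that $s_1,\dots,s_k\in\bar B$, with $0\leq k\leq r$, span a space of dimension $k$ on a dense open set and of dimension $k-1$ at the finitely many remaining points. Choose $s_{k+1}$ outside the span at those points. If $k<r$, also choose it outside the span at one closed point of the dense open set on each component of $\Omega$. By induction we obtain $r+1$ sections which generate $B$.

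The kernel of $\cO_\Omega^{\oplus r+1}\to B$ is $(\det B)^{-1}\cong\cO_\Omega$. Adding $\cO_\Omega^{\oplus r-1}$ to the kernel and to the middle term gives the sequence.
\end{proof}

\subsection{Functions with poles}

The next argument is familiar from the construction of ample line bundles on separated curves.

\begin{lemma}\label{poles}
Let $S$ be a separated noetherian algebraic space, $S_0$ a dense affine open, and $\Gamma\subset S\setminus S_0$ a finite set of codimension $1$ points. There is an $a\in\cO(S_0)$ with the following property. If $R$ is the local ring at a point of $\Gamma$ and $w\in R$ is a parameter, then $a$ is invertible in $R_w$, and for each $b\in R_w$ the element $a^{-m}b$ lies in the image of $R$ for all $m\gg0$.
\end{lemma}

\begin{proof}
The points of $\Gamma$ are schematic by Proposition \ref{known}(1). By the Krull--Akizuki theorem, the normalizations of the components of their local rings are semilocal Dedekind domains. Let $v_1,\dots,v_s$ be all the resulting valuations. Since $S$ is separated, no $v_i$ has a center on $S_0$, so there are $a_i\in\cO(S_0)$ with $v_i(a_i)<0$. If $v_1,\dots,v_{i-1}$ are negative on a function $a$ and $v_i$ is not, then $v_1,\dots,v_i$ are negative on $a^k+a_i$ for $k\gg0$. Hence there is an $a$ on which all the $v_i$ are negative.

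This $a$ is invertible in the artinian ring $R_w$. For large $k$, both $a^{-1}$ and $a^{-k}/w$ are integral over $R$, as one checks in the residue fields of $R_w$. The algebra they generate is thus contained in $w^{-l}\bar R$ for some $l$, where $\bar R$ is the image of $R$. Therefore $a^{-m}\in w^{\lfloor m/k\rfloor-l}\bar R$ for all $m\geq0$.
\end{proof}

\subsection{A global extension}

\begin{proposition}\label{extension}
Let $A$ and $B$ be twisted vector bundles of the same constant positive rank and with trivial determinants, defined over big opens $U_A$ and $U_B$. Suppose that $U_A\cup U_B$ contains all points of codimension $2$, and let $K\subset U_A\cap U_B$ be admissible. Then there is a twisted vector bundle $V$, defined outside a closed set of codimension $\geq3$, which over a big open containing $K$ is an extension of $B^{\oplus e}$ by $A^{\oplus e}$ for some $e\geq1$.

If $U_A=X$ and $\bar B$ is a coherent extension of $B$ to $X$, we may require the projection to $B^{\oplus e}$ to extend to a map $V\to\bar B^{\oplus e}$.
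\end{proposition}

\begin{proof}
Put $W=U_A\cap U_B$, and let $T$ be the finite set of codimension $2$ points outside $W$. Replace $A$ and $B$ by $A^{\oplus e}$ and $B^{\oplus e}$, where $e$ is a common multiple of the integers which Lemma \ref{local} attaches to the points of $T$. Let $M$ be a coherent sheaf on $X$ extending $\mathcal{H}om(B,A)|_W$. The lemma gives classes $\xi_\eta\in\HH^1(\Omega_\eta,M)$, for $\eta\in T$, whose middle terms extend over $\cO^h_\eta$.

\medskip
\noindent\emph{Step 1: Globalizing the local classes.} Let $j:W\to X$ be the inclusion. The sheaf $\mathrm{R}^1j_*M$ vanishes on $W$, and its pullback to $\cO^h_\eta$ is $\HH^1(\Omega_\eta,M)$. Spread out the $\xi_\eta$ and glue them to zero on $W$, as in Lemma \ref{glue}. After deleting from $X$ a closed subset of $X\setminus W$ which misses $T$, we find that they come from a global section of $\mathrm{R}^1j_*M$. The deleted set has codimension $\geq3$. The set $K$ remains admissible, because a finite subset of a quasi-affine scheme lies in an affine open.

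Choose $U_0$ and $S$ as in Lemma \ref{twostrata}. Only finitely many codimension $1$ points of $X$ lie on $S$. Take an affine open $X_1$ containing them, and a function $x$ on $X_1$ which vanishes on $S$ but at no generic point of $X_1$. After shrinking $X_1$ around these points, we have $S\cap X_1=V(x)$ as sets. Only finitely many codimension $2$ points lie in $S\setminus X_1$. Apply Lemma \ref{twostrata} to get $U=U_0\cup S_0$ containing these points, $T$ and $K$. The Leray sequence
\[\HH^1(U\cap W,M)\to\HH^0(U,\mathrm{R}^1j_*M)\to\HH^2(U,j_*j^*M)=0\]
yields a class $\xi\in\HH^1(U\cap W,M)$ restricting to each $\xi_\eta$.

Let $\Gamma$ be the finite set of codimension $2$ points outside $U$. By construction $\Gamma\subset S\cap X_1\cap W$, and the codimension $2$ points outside $U\cap W$ are those of $T\sqcup\Gamma$. We will correct $\xi$ at $\Gamma$ by adding a class from $\HH^1(U,M)$. This does not change the $\xi_\eta$, since $T\subset U$.

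\medskip
\noindent\emph{Step 2: Principal parts along $S$.} Let $i:U_0\to X$ be the inclusion and let $\cH$ be the cokernel of $M\to i_*i^*M$. Since $i$ and $S_0$ are affine, we have $\HH^0(U,\cH)=\HH^1_S(U,M)$. This gives a map
\[\partial:\HH^0(U,\cH)\to\HH^1(U,M).\]
For $\gamma\in\Gamma$, let $R$ be the local ring of $X_1$ at $\gamma$, let $\Omega$ be its punctured spectrum, and complete $x$ to a system of parameters $(x,w)$. Writing $M$ also for the stalk at $\gamma$, the restriction of $\partial$ to $\Omega$ is the quotient map
\[\HH^0(\Omega,\cH)=M_{xw}/M_w\longrightarrow M_{xw}/(M_x+M_w)=\HH^1(\Omega,M).\]
Choose $N\geq1$ so large that at each $\gamma$ the class $\xi$ is represented by $\psi/(x^{N-1}w^N)$ for some $\psi\in M$.

Over a field, twisted vector bundles of the same rank are isomorphic. By the Chinese remainder theorem in the semilocal ring of $\Gamma$, there is therefore a section $\phi\in M(X_1)$ which is an isomorphism $B\to A$ at every point of $\Gamma$. The section $\phi/x^N\in\cH(X_1)$ is killed by a power $I^k$ of the ideal of $S$. Let $S'=V(I^k)$, and let $S_0'\subset S'$ be the affine open corresponding to $S_0$. The subsheaf of $\cH$ killed by $I^k$ is quasi-coherent on $S'$. Clearing denominators on $S_0'$, we find a function $c\in\cO(S_0')$ and a section $\theta\in\HH^0(U,\cH)$ killed by $I^k$ such that, at the generic points of $S\cap X_1$, the function $c$ is invertible and $\theta=c\phi/x^N$.

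\medskip
\noindent\emph{Step 3: Reduction to Koszul classes.} Apply Lemma \ref{poles} to $S'$, $S_0'$ and $\Gamma$ to obtain $a\in\cO(S_0')$. For $m\gg0$ and every $\gamma\in\Gamma$, the unit $(a^mc)^{-1}$ of $(R/I^k)_w$ is the image of an element $y=w^Ny'$ with $y'\in R$. Then $(x,y)$ is a system of parameters of $R$, and in $\HH^0(\Omega,\cH)=M_{xy}/M_y$ we have
\[a^m\theta+\frac{\psi}{x^{N-1}w^N}=\frac{\phi+xy'\psi}{x^Ny}.\]
The numerator is an isomorphism $B\to A$ over $R$, because $x$ lies in the maximal ideal. If we use it to identify $B$ with $A$, the restriction of $\xi+\partial(a^m\theta)$ to $\Omega$ is, up to sign, the class of the Koszul sequence
\[0\to A\to A^{\oplus2}\xrightarrow{(x^N,\,y)}A\to0.\]
Its middle term extends over $R$, and so does the projection to $B$.

Let $V$ be the extension over $U\cap W$ with class $\xi+\partial(a^m\theta)$. It satisfies the hypothesis of Lemma \ref{glue} at $T$ and at $\Gamma$, which proves the first assertion. The second follows from the last sentences of Lemmas \ref{local} and \ref{glue}.
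\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $K$ be the given finite set, and choose a $\mu_n$-gerbe giving rise to $\alpha$. By Lemma \ref{twostrata} and Proposition \ref{known}(2), there is a twisted vector bundle $A$ of constant positive rank over a big open $U_A\supset K$. In the same way there is one, $B$, over a big open containing $K$ and the codimension $2$ points outside $U_A$.

After replacing $A$ by $A^{\oplus n}$, its determinant $L$ is untwisted. If $r$ is now the rank of $A$, the twisted bundle $A^{\oplus r-1}\oplus(A\otimes L^{-1})$ has trivial determinant. Treat $B$ likewise and take direct sums to make the ranks equal. Proposition \ref{extension} then gives the required twisted vector bundle.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{gross}}]
We use the trivial gerbe, with $n=1$. Let $F$ be coherent and let $K$ be a finite set of codimension $2$ points. By Lemma \ref{twostrata} and Proposition \ref{known}(3), over a big open containing $K$ there is a surjection $B\to F$ from a vector bundle of constant rank. Adding the summand $(\det B)^{-1}$ makes the determinant trivial. Extend the map to a map $\bar B\to F$ of coherent sheaves on $X$, and apply Proposition \ref{extension} with $A$ free. We get a vector bundle $V$, defined outside codimension $3$, and a map $V\to F$ which is surjective on a big open containing $K$. Repeat this with $K$ the set of codimension $2$ points where the first map is not surjective. The sum of the two maps is surjective outside codimension $3$.

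If $X$ is a scheme, choose a finite affine open cover $\{X_i\}$ and let $I_i$ be the ideal of $X\setminus X_i$. There is an open $U$, with complement of codimension $\geq3$, on which each $I_i$, and hence each power $I_i^m$, is a quotient of a vector bundle. A coherent sheaf $F$ on $U$ is globally generated on the quasi-affine scheme $U\cap X_i$, and each section there extends to a map $I_i^m|_U\to F$ for some $m$. So $F$ is a quotient of a vector bundle.
\end{proof}

\section{A Contraction with few Vector Bundles}

From now on we work over $\CC$. We use the same letter for a divisor class and its pullbacks.

\subsection{Bogomolov's inequality without semistability}

Let $W$ be a smooth projective threefold. A divisor class $\omega$ defines a symmetric form $q_\omega(u,v)=\omega uv$ on $N^1(W)_{\mathbf{R}}$. By the Hodge index theorem, $q_\omega$ is nondegenerate with one positive eigenvalue if $\omega$ is ample. Hence it has at most one positive eigenvalue if $\omega$ is nef.

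\begin{definition}
Let $\omega$ be nef and big. A numerical curve class $\delta$ is \emph{$\omega$-positive} if $\delta=\omega\theta$ for some $\theta\in N^1(W)_{\mathbf{R}}$ with $\omega\theta^2>0$ and $\omega^2\theta>0$.
\end{definition}

This property is preserved by pullback along generically finite surjections of smooth projective threefolds.

\begin{lemma}\label{perturb}
If $\delta$ is $\omega$-positive and $\lambda$ is ample, then $\delta$ is $(\omega+\epsilon\lambda)$-positive for all small $\epsilon>0$.
\end{lemma}

\begin{proof}
The hyperplane $\delta^\perp\subset N^1(W)_{\mathbf{R}}$ is the $q_\omega$-orthogonal of $\theta$, so $q_\omega$ is negative semidefinite on it. A nonzero isotropic vector $u\in\delta^\perp$ lies in the radical of $q_\omega$. Thus $q_\lambda(u,\omega)=q_\omega(u,\lambda)=0$, and since $q_\lambda(\omega,\omega)>0$ we get $q_\lambda(u,u)<0$. By compactness of the unit sphere, $q_{\omega'}$ is negative definite on $\delta^\perp$ for $\omega'=\omega+\epsilon\lambda$ and small $\epsilon>0$.

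As $q_{\omega'}$ is nondegenerate, we can write $\delta=\omega'\theta'$. Its signature forces $\omega'\theta'^2>0$. Finally $\omega'^2\theta'=\omega'\delta>0$ for small $\epsilon$.
\end{proof}

We now combine the Harder--Narasimhan filtration with the Hodge index theorem, as in the usual treatment of Bogomolov instability \cite[\S 7.3]{HL}. Here triviality along divisors takes over the role of semistability.

\begin{proposition}\label{bogomolov}
Let $\omega$ be an ample $\QQ$-divisor class. Let $D_k\subset W$ be prime divisors with nef classes $\varphi_k$ on $D_k$, and suppose that the curve class $\delta=\sum_k\varphi_k\cap[D_k]$ is $\omega$-positive. Let $V$ be a reflexive sheaf which is locally free near each $D_k$ and trivial on each $D_k$. If $\ch_2(V)\,\omega\geq0$, then $V$ is a successive extension of unitary flat vector bundles.
\end{proposition}

\begin{proof}
Write $q=q_\omega$ and $\delta=\omega\theta$. Put $a=q(\omega,\omega)$, $b=q(\omega,\theta)$ and $c=q(\theta,\theta)$, all of which are positive. We claim that
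\begin{equation}\label{lorentz}
b\,q(u,u)<2\,q(u,\omega)\,q(u,\theta)\qquad\text{for all }u\neq0.
\end{equation}
It suffices to check this on the span of $\omega$ and $\theta$ and on its $q$-orthogonal complement. It is clear on the complement, where $q$ is negative definite, and on the span if this is a line. Otherwise $b^2>ac$, and for $u=s\omega+t\theta$ the right side minus the left side is $abs^2+2acst+bct^2$, which is positive definite.

Let $0=V_0\subset\dots\subset V_m=V$ be the Harder--Narasimhan filtration for $\omega$-slope. Let $r_i$ be the rank of $V_i/V_{i-1}$, and put $u_i=c_1(V_i/V_{i-1})/r_i$. The slopes $\mu_i=q(u_i,\omega)$ decrease. Since $V_j$ is saturated, it is a subbundle in codimension $1$. So the map $\det V_j\to\bigwedge^{\operatorname{rk}V_j}V$ is nonzero on each $D_k$, and $(\det V_j)^{-1}|_{D_k}$ has a nonzero section. Therefore $c_1(V_j)\,\delta\leq0$, while $c_1(V)\,\delta=0$. Summation by parts gives
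\[\sum_i r_i\,q(u_i,\omega)\,q(u_i,\theta)=\sum_{j<m}(\mu_j-\mu_{j+1})\,c_1(V_j)\,\delta\leq0.\]
Bogomolov's inequality \cite[Theorem 7.3.1]{HL} for the semistable quotients says that $2\ch_2(V_i/V_{i-1})\,\omega\leq r_i\,q(u_i,u_i)$. Hence
\[0\leq2\ch_2(V)\,\omega\leq\sum_i r_i\,q(u_i,u_i).\]
By \eqref{lorentz}, all the $u_i$ vanish. So $V$ is slope semistable with $c_1(V)\,\omega^2=\ch_2(V)\,\omega=0$. By \cite[Theorem 2]{Simpson}, a reflexive sheaf with these properties is a successive extension of stable vector bundles with vanishing Chern classes. These are unitary flat by \cite{UY}.
\end{proof}

\subsection{Two finite covers of $\PP^3$}

For a variety mapping to $\PP^3$, we write $H$ for the pullback of the hyperplane class. The first cover provides a positive curve class.

\begin{lemma}\label{first}
There is a smooth simply connected threefold $Y_1$ with a finite map to $\PP^3$, disjoint smooth connected surfaces $E_1,E_2\subset Y_1$ with ample conormal bundles, and a nef class $\varphi$ on $E_1$ such that $\delta=\varphi\cap[E_1]$ is $H$-positive.
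\end{lemma}

\begin{proof}
Take a smooth quadric in $\PP^3$ and a smooth curve $C$ of bidegree $(3,7)$ on it. Let $Y_1$ be the blow-up of $\PP^3$ along $C$ and a point off the quadric, with exceptional divisors $F$ and $E_2$. Let $h$ be the pullback of the hyperplane class under the blow-up. The strict transform $E_1\cong\PP^1\times\PP^1$ of the quadric has conormal bundle $\cO(1,5)$, and $E_2\cong\PP^2$ has conormal bundle $\cO(1)$.

Let $\varphi$ be the class of the ruling which meets $C$ three times. Then $h\delta=1$, $F\delta=3$ and $E_2\delta=0$. Since $h^3=1$, $h^2F=0$ and $hF^2=-10$, we have $\delta=h\theta$ for $\theta=h-\frac{3}{10}F$. Moreover $h^2\theta=1$ and $h\theta^2=\frac{1}{10}$. By Lemma \ref{perturb}, $\delta$ is $\omega$-positive for some ample $\QQ$-class $\omega$. Four general sections of a very ample multiple of $\omega$ define the required finite map.
\end{proof}

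The second cover controls cycles of codimension two. We use Nori's connectivity theorem, together with the spreading-out argument for which he devised it.

\begin{Theorem}[{Nori \cite[Theorem 4]{Nori}}]\label{nori}
Let $Q$ be a smooth projective variety of dimension $m+2$ with an ample line bundle $L$. For $k\gg0$ the following holds. If $T\to\HH^0(Q,L^{\otimes k})^{\oplus2}$ is a smooth morphism whose image parametrizes smooth complete intersections, and $\mathcal{Z}\subset Q\times T$ is the corresponding family, then $\HH^j(Q\times T,\QQ)\to\HH^j(\mathcal{Z},\QQ)$ is bijective for $j<2m$ and injective for $j=2m$.
\end{Theorem}

\begin{proposition}\label{second}
For each $c>0$ there is a smooth simply connected threefold $Y_2$ with a finite map to $\PP^3$, and a divisor $G=G_1+G_2$ consisting of two disjoint smooth connected surfaces, such that
\begin{enumerate}
\item $2H-G$ is nef, and $-G-cH$ is ample on $G$,
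\item $H$ has degree $1$ on some element of $\pi_2(Y_2)$, and
\item if $\gamma\in\CH^2(Y_2)_\QQ$ restricts to zero in $\CH^2(G)_\QQ$, then $\gamma H=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q$ be the blow-up of $\PP^5$ along two disjoint coordinate planes, with exceptional divisors $G_1',G_2'$, and let $H$ be the hyperplane class. The classes $\xi_i=H-G_i'$ are base point free. We have $G_i'=\PP^2\times\PP^2$, with hyperplane classes $H$ and $\xi_i$ and conormal class $\xi_i-H$. The group $\HH^4(Q,\QQ)$ has a basis consisting of $H^2$, the $HG_i'$ and the $G_i'^2$. Since $H^2$, $H(H-\xi_i)$ and $(H-\xi_i)^2$ are independent on $G_i'$, the map
\begin{equation}\label{inject}
\HH^4(Q,\QQ)\to\HH^4(G_1',\QQ)\oplus\HH^4(G_2',\QQ)
\end{equation}
is injective.

Two general forms of bidegree $(2,2)$ cut out a surface in $\PP^2\times\PP^2$ which is finite over both factors, because pairs of ternary quadratic forms with a common factor have codimension $4$. So $H$ and $\xi_i-\epsilon H$ are ample on this surface, for some $\epsilon>0$. Choose $d\geq2$ with $\epsilon d\geq c+1$. Pull the two forms back by the $d$th power map of the first factor, and raise them to the $k$th power. This gives forms of bidegree $(2dk,2k)$ on whose zero scheme $H$ and $\xi_i-(c+1)H$ are ample. Ampleness is open in proper families, so for every $k\geq1$ the same holds for a general pair of this bidegree.

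The class $L=(d-1)H+\xi_1+\xi_2$ is very ample on $Q$ and has bidegree $(d,1)$ on each $G_i'$. Take $k$ so large that all sections of $2kL$ on $G_i'$ lift to $Q$, and that Theorem \ref{nori} applies to $2kL$ on $Q$, $G_1'$ and $G_2'$. Let $Y_2\subset Q$ be cut out by two sections of $2kL$ whose coefficients, in a basis defined over $\QQ$, are algebraically independent. Put $G_i=Y_2\cap G_i'$. Then $Y_2$ and the $G_i$ are smooth and connected, and (1) holds. As $H$ is ample on $G$, the map $Y_2\to\PP^5$ is finite, and a general linear projection gives a finite map to $\PP^3$. The Lefschetz theorem gives (2) and simple connectivity.

Let $\gamma$ be as in (3). A cycle representing $\gamma$, and a rational equivalence of its restriction to zero, are defined over a finitely generated $\overline{\QQ}$-subalgebra of $\CC$ containing the coefficients of $Y_2$. After localization, its spectrum is smooth over the parameter space, which it dominates. Extending scalars to $\CC$, we obtain $T$ as in Theorem \ref{nori}, families $\mathcal{G}_i\subset\mathcal{Y}$ over $T$, a point $t\in T(\CC)$ with fiber $Y_2$, and a class in $\HH^4(\mathcal{Y},\QQ)$ which restricts to $[\gamma]$ on $Y_2$ and to zero on the $\mathcal{G}_i$. Note that $T$ is also smooth over the parameter spaces attached to the $G_i'$.

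By Theorem \ref{nori} with $m=3$, our class comes from some $\beta\in\HH^4(Q\times T,\QQ)$. By the same theorem with $m=2$, $\beta$ vanishes on each $G_i'\times T$. The injectivity of \eqref{inject} shows that $\beta$ vanishes on $Q\times\{t\}$. Hence $[\gamma]=0$.
\end{proof}

\subsection{Construction}\label{construction}

Put $E=E_1+E_2$. Choose an integer $a>0$ such that $-aE-2H$ is ample on $E$, and then $c>0$ such that $cH-aE$ is nef on $Y_1$. Take $Y_2$ as in Proposition \ref{second} for this $c$, and set
\[Y=Y_1\times_{\PP^3}Y_2.\]
After composing one of the two maps with a general automorphism of $\PP^3$, the threefold $Y$ is smooth \cite[Theorem 2]{Kleiman}. We keep the names $E_i$ and $G_j$ for their preimages in $Y$.

Recall the theorems of Fulton--Hansen and Deligne \cite[Theorems 3.1 and 9.2]{FL}. Let $Z$ be a smooth connected variety of dimension $\geq5$, finite over $\PP^3\times\PP^3$. Then the preimage $Z_\Delta$ of the diagonal is connected, and there is an exact sequence
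\[\pi_2(Z)\to\ZZ\to\pi_1(Z_\Delta)\to\pi_1(Z)\]
whose first map is the difference of the two degrees. It follows that $Y$ and the surfaces $E_i,G_j\subset Y$ are connected. By Proposition \ref{second}(2), $Y$ is simply connected. Each $E_i$ meets each $G_j$, because any two surfaces in $\PP^3$ meet.

Consider the connected effective divisor $D=aE+G$. The identities
\[-D=(-aE-2H)+(2H-G)=(-G-cH)+(cH-aE)\]
show that $-D$ is ample on $E$ and on $G$, and hence on $D$. A divisor with ample conormal bundle can be contracted to a point, analytically by \cite{Grauert} and in the category of algebraic spaces by \cite[\S\S 6--7]{Artin}. Let
\[f:Y\to X\]
be this contraction, with $f_*\cO_Y=\cO_X$, and let $x=f(D)$. The algebraic space $X$ is proper and normal.

\begin{proposition}\label{flat}
Let $p:W\to Y$ be a surjection from a smooth projective threefold, and let $F$ be a $\QQ$-divisor on $W$ with $H-F$ ample. Let $V$ be a reflexive sheaf on $W$ which is locally free near $p^{-1}(D)$ and trivial on each of its reduced irreducible components. If $\ch_2(V)F=0$, then $V$ is a successive extension of unitary flat vector bundles.
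\end{proposition}

\begin{proof}
Let $p_i:W\to Y_i$ be the two projections. In $\CH_0(G)_\QQ$, for the divisor $G\subset Y_2$, the projection formula gives
\[\big(p_{2*}\ch_2(V)\big)|_G=p_{2*}\big(\ch_2(V)\cap[p_2^*G]\big)=0.\]
So $\ch_2(V)H=0$ by Proposition \ref{second}(3).

Write $p_1^*E_1=\sum m_kD_k$ with $D_k$ prime. The class $p_1^*\delta=\sum m_k\varphi\cap[D_k]$ is $H$-positive. By Lemma \ref{perturb}, it is $\omega$-positive for the ample class $\omega=H+\epsilon(H-F)$, where $\epsilon>0$ is small and rational. Since $\ch_2(V)\,\omega=0$, Proposition \ref{bogomolov} applies.
\end{proof}

\section{Brauer classes on Contractions of Surfaces need not be Geometric}

\subsection{Failure near a single point}

As in \cite[\S 4.2]{Mathur}, we obtain Brauer classes from torsion line bundles near the exceptional locus.

\begin{proof}[\textbf{Proof of Theorem \ref{space}}]
Let $f:Y\to X$ be as in \S\ref{construction}, and let $U$ be an open neighborhood of $x$. By Proposition \ref{second}(3), every curve in $Y$ meets $G$. So the complement of $f^{-1}(U)$ is finite, and $\HH^0(U,\cO_U)=\CC$.

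Given a vector bundle on $U$, let $V$ be the reflexive extension to $Y$ of its pullback. Proposition \ref{flat} applies with $W=Y$ and $F=0$. As $Y$ is simply connected, its unitary flat bundles are trivial and $\HH^1(Y,\cO_Y)=0$. Hence $V$ is trivial, and pushing forward gives (1).

If $\mathcal{A}$ is an Azumaya algebra on $U$, then (1) shows that $\HH^0(U,\mathcal{A})\otimes_\CC\cO_U\to\mathcal{A}$ is an isomorphism of algebras. Restricting to a point, we see that $\HH^0(U,\mathcal{A})$ is a matrix algebra. This proves (2).

Put $Y^{sh}=Y\times_X\Spec\cO^{sh}_{X,x}$. The Leray spectral sequence gives an exact sequence
\[\Pic(f^{-1}(U))\to\Pic(Y^{sh})\to\HH^2(U,\Gm),\]
whose first term is the finitely generated group $\Pic(Y)$. The Kummer sequence and proper base change identify the torsion of $\Pic(Y^{sh})$ with $\HH^1(D,\QQ/\ZZ)$. The surfaces $E$ and $G$ each have two connected components, and $E\cap G$ has at least four. By the Mayer--Vietoris sequence, $\HH^1(D,\QQ/\ZZ)$ contains a copy of $\QQ/\ZZ$. Its image in $\Br'(U)$ is its quotient by a finite group, which is again isomorphic to $\QQ/\ZZ$.
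\end{proof}

\begin{remark}\label{strata}
Choose a dense affine open of $X$, and a dense affine open of its complement. What remains has dimension $\leq1$, so each of its points has an affine neighborhood in it. Thus $x$ has an open neighborhood with three affine strata, and Proposition \ref{known}(2) fails for such spaces. It also follows that $x$ has no neighborhood with two affine strata, which answers negatively the first part of the question ending \cite[\S 3]{MS}.
\end{remark}

\subsection{Passing to a scheme}

We do not control the fundamental group of a finite cover of $X$ by a scheme. We therefore take a further cover, with singular points supporting classes that no flat bundle can realize.

\begin{proof}[\textbf{Proof of Theorem \ref{variety}}]
By \cite[Tag 09YC]{stacks} there is a finite surjection $X'\to X$ from a scheme, which we may take to be integral and normal. Let $Y'$ be the normalization of $Y$ in $\CC(X')$. Resolve $Y'$ by blowing up over its singular locus. This gives a smooth projective $W'$ and an exceptional $\QQ$-divisor $F'$ such that $H-F'$ is ample.

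Let $J$ be a projectively normal abelian surface, $T$ the projective cone over it, and $v$ the vertex. The blow-up $\widetilde T$ of $v$ is a $\PP^1$-bundle over $J$. Let $\overline W\subset W'\times T$ be the intersection of three general members of a sufficiently ample linear system, and let $W$ be its preimage in $W'\times\widetilde T$. By Bertini's theorem $W$ is smooth and connected, and by the dimension count of \cite[Lemma 3.1]{KV} the map $\overline W\to W'$ is finite.

The three divisors meet $W'\times\{v\}$ transversally in points $y_i=(w_i,v)$, for $1\leq i\leq s$ with $s\geq2$, and the $w_i$ lie in the locus where $W'\to X'$ is an isomorphism. At $y_i$ the map $\overline W\to T$ is \'etale, so $\overline W$ is normal. The map $W\to\overline W$ contracts the surfaces $J_i=\{w_i\}\times J$ to the points $y_i$. For $F=F'+\epsilon\sum J_i$ with $\epsilon>0$ small and rational, $H-F$ is ample on $W$.

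Let $X''$ and $Y''$ be the normalizations of $X$ and $Y$ in $\CC(W)$. Then $X''$ is finite over $X'$, so it is a complete normal variety, and $Y''$ is projective. The map $Y''\to X''$ contracts the preimage of $D$ to finitely many points and is an isomorphism elsewhere. Over the locus where $W'\to X'$ is an isomorphism we have $\overline W=X''$, so we regard the $y_i$ as points of $X''$. Write $g:W\to X''$ for the natural map.

The open set $W^\circ=W\setminus\bigcup J_i$ is a general three-dimensional linear section of the smooth quasi-projective variety $W'\times(T\setminus\{v\})$, which is a line bundle over $W'\times J$. By the quasi-projective Lefschetz theorem \cite[Part II, \S 1.2]{GM}, the composite
\[\pi_1(W^\circ)\to\pi_1(W)\to\pi_1(W'\times J)\]
is an isomorphism. The first map is surjective, so the second is an isomorphism. Consequently a unitary flat bundle on $W$ has isomorphic restrictions to $J_1\cong J$ and $J_2\cong J$.

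Choose an open neighborhood $U_1$ of $y_1$ such that $g$ is an isomorphism over $U_1\setminus\{y_1\}$, and put $U_2=X''\setminus\{y_1\}$. Pullback along $W\to J$ and the Mayer--Vietoris boundary map give a homomorphism
\[(\QQ/\ZZ)^4\cong\Pic(J)_{\mathrm{tors}}\to\Pic(U_1\cap U_2)\to\HH^2(X'',\Gm).\]
It remains to show that a torsion line bundle $L$ with geometric image is trivial.

A twisted vector bundle for this class consists of vector bundles $V_1$ on $U_1$ and $V_2$ on $U_2$, of rank $r>0$, with an isomorphism $V_1\otimes L\cong V_2$ on the overlap. Gluing $g^*V_1\otimes L$ to $g^*V_2$, we obtain a vector bundle $V$ on $W$ with
\[V|_{J_1}\cong L^{\oplus r}\qquad\text{and}\qquad V|_{J_2}\cong\cO_J^{\oplus r}.\]
Each component of the preimage of $D$ maps to a point of $U_2$, so $V$ is trivial on it. Each component of $F$ other than $J_1$ maps to a subset of $U_2$ of dimension $\leq1$, and $L$ is torsion, so $\ch_2(V)F=0$. By Proposition \ref{flat}, $V$ has a nonzero unitary flat subbundle $P$.

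Since $\pi_1(J)$ is abelian, $P|_{J_1}\cong P|_{J_2}$ is a sum of numerically trivial line bundles. Any summand has a nonzero map to $L$ and a nonzero map to $\cO_J$. Both maps must be isomorphisms, so $L$ is trivial.
\end{proof}

\begin{remark}\label{higher}
A closed subset of $X''\times\PP^m$ of codimension $\geq4$ misses $X''\times\{t\}$ for general $t$. So the pullback of a non-geometric class on $X''$ is not geometric on the complement of any such subset. The bound in Theorem \ref{main} is therefore optimal for complete normal complex varieties of every dimension $\geq3$.
\end{remark}

\begin{remark}
Separatedness cannot be dropped from Theorem \ref{main}, by the example in \cite{EHKV}. Our proof does not decide whether an affine diagonal would suffice. Also, Proposition \ref{second} uses transcendental coefficients, so our construction gives no example over $\overline{\QQ}$.
\end{remark}

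\begin{thebibliography}{99}

\bibitem{Artin} M. Artin, Algebraization of formal moduli II. Existence of modifications, \emph{Ann. of Math.} 91 (1970), 88--135.

\bibitem{deJong} A. J. de Jong, A result of Gabber, unpublished note.

\bibitem{EHKV} D. Edidin, B. Hassett, A. Kresch and A. Vistoli, Brauer groups and quotient stacks, \emph{Amer. J. Math.} 123 (2001), 761--777.

\bibitem{FL} W. Fulton and R. Lazarsfeld, Connectivity and its applications in algebraic geometry, Lecture Notes in Math. 862, Springer, 1981, 26--92.

\bibitem{Gabber} O. Gabber, Some theorems on Azumaya algebras, Lecture Notes in Math. 844, Springer, 1981, 129--209.

\bibitem{GHM} F. Gallardo, F. Hernandez and S. Mathur, Azumaya algebras on abelian torsors, arXiv:2612.35676.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{Grauert} H. Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, \emph{Math. Ann.} 146 (1962), 331--368.

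\bibitem{GrossThesis} P. Gross, \emph{Vector bundles as generators on schemes and stacks}, thesis, D\"usseldorf, 2010.

\bibitem{Gross} P. Gross, The resolution property of algebraic surfaces, \emph{Compos. Math.} 148 (2012), 209--226.

\bibitem{Brauer2} A. Grothendieck, Le groupe de Brauer II, in \emph{Dix expos\'es sur la cohomologie des sch\'emas}, North-Holland, 1968, 67--87.

\bibitem{HR} J. Hall and D. Rydh, Mayer--Vietoris squares in algebraic geometry, \emph{J. Lond. Math. Soc.} 107 (2023).

\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{Kleiman} S. Kleiman, The transversality of a general translate, \emph{Compositio Math.} 28 (1974), 287--297.

\bibitem{KV} A. Kresch and A. Vistoli, On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map, \emph{Bull. London Math. Soc.} 36 (2004), 188--192.

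\bibitem{Mathur} S. Mathur, Experiments on the Brauer map in high codimension, \emph{Algebra Number Theory} 16 (2022). Section numbers refer to arXiv:2002.12205.

\bibitem{MS} S. Mathur and S. Schr\"oer, The resolution property holds away from codimension three, \emph{Trans. Amer. Math. Soc.} 376 (2023). Section numbers refer to arXiv:2109.09623.

\bibitem{Nori} M. Nori, Algebraic cycles and Hodge theoretic connectivity, \emph{Invent. Math.} 111 (1993), 349--373.

\bibitem{Schroer} S. Schr\"oer, There are enough Azumaya algebras on surfaces, \emph{Math. Ann.} 321 (2001), 439--454.

\bibitem{SV} S. Schr\"oer and G. Vezzosi, Existence of vector bundles and global resolutions for singular surfaces, \emph{Compos. Math.} 140 (2004), 717--728.

\bibitem{Simpson} C. Simpson, Higgs bundles and local systems, \emph{Publ. Math. IH\'ES} 75 (1992), 5--95.

\bibitem{stacks} The Stacks Project Authors, \emph{The Stacks Project}.

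\bibitem{UY} K. Uhlenbeck and S.-T. Yau, On the existence of Hermitian--Yang--Mills connections in stable vector bundles, \emph{Comm. Pure Appl. Math.} 39 (1986), S257--S293.

\end{thebibliography}

\end{document}
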